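\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\newcommand{\BC}{\mathbb C}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BF}{\mathbb F}
\newcommand{\bK}{\mathbf K}\newcommand{\bC}{\mathbf C}
\newcommand{\bB}{\mathbf B}\newcommand{\WW}{\mathsf W}
\newcommand{\CA}{\mathcal A}\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}\newcommand{\CD}{\mathcal D}
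\newcommand{\ol}{\overline}\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}\newcommand{\vph}{\varphi}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[The Shafarevich Conjecture with prescribed discriminant]
{On the Shafarevich Conjecture with prescribed discriminant:
a bound independent of the number of singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count stable families of canonically polarized manifolds of dimension $n$
and canonical volume $v$ over a curve of genus $g$. We prove that those with a
given discriminant divisor fall into a number of deformation types that is
bounded in terms of $g$, $n$ and $v$ alone. In particular, the bound does not
depend on the number of singular fibers. No Torelli or rigidity hypothesis is
made. The proof combines a height inequality, obtained from Witt jets, with an
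extension theorem for moduli maps.
\end{abstract}
\maketitle

\section{Introduction}

Fix a smooth projective curve $B$ of genus $g$ and a set $S\subset B$ of $s$
points. Shafarevich predicted, and Parshin and Arakelov proved, that only
finitely many non-isotrivial families of curves of a given genus $\ge2$ are
smooth over $B\sm S$. Their number is bounded in terms of $s$ and the two
genera by Caporaso \cite{C}, and effectively so by Heier \cite{H}. When the
fibers are canonically polarized manifolds of dimension $n$ and volume $v$,
one has to count deformation types. Heier and Takayama \cite{HT} bound their
number by an effective constant $C(g,s,n,v)$.

Such a constant must grow with $s$, since $S$ only says where a family is
allowed to degenerate. We show that $s$ disappears from the bound once the
degenerations are prescribed with their multiplicities.

Let $\CM$ be the reduced moduli stack of canonically polarized manifolds of
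dimension $n$ and volume $v$, and $\ol\CM$ its closure in the moduli stack of
stable varieties. This is a proper Deligne--Mumford stack with projective
coarse space $\ol M\supset M$ \cite{Ko}. Fix an ideal sheaf $\CI$ on $\ol M$,
defined over $\ol\BQ$, with zero set $\ol M\sm M$; the reduced ideal will do.
A stable family $f:X\to B$ with smooth general fiber has a moduli map
$\mu_f:B\to\ol M$. Its {\it discriminant} is the effective divisor on $B$
defined by $\mu_f^{-1}\CI$. Its support is the set of points with singular
fiber.

\begin{thm}\label{mt}
There is a constant $C(g,n,v)$ with the following property. For every smooth
projective curve $B$ of genus $g$ and every effective divisor $\Delta$ on $B$,
there are at most $C(g,n,v)$ deformation types of stable families over $B$
that have discriminant $\Delta$ and whose general fiber is a canonically
polarized manifold of dimension $n$ and volume $v$.
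\end{thm}

Deformation types are understood as in \cite{HT}, with $S$ the support of
$\Delta$.

\begin{dfn}
Two families are {\it of the same deformation type} if their restrictions to
$B\sm S$ both occur in one smooth family of canonically polarized manifolds
over $P\times(B\sm S)$, with $P$ an irreducible quasi-projective variety.
\end{dfn}

Call $f:X\to B$ a {\it Lefschetz fibration} if $X$ is smooth, $K_X$ is
$f$-ample, and every singular fiber has exactly one singular point, which is a
node. For these no multiplicities need to be specified.

\begin{cor}\label{lef}
The number of deformation types of Lefschetz fibrations over $B$ with fibers
of dimension $n$ and volume $v$, and with a given set of critical values, is
bounded in terms of $g$, $n$ and $v$.
\end{cor}

\begin{rem}
(1) Unlike the constant of \cite{HT}, ours is not effective.

(2) Stability is needed. Twisting a non-isotrivial hyperelliptic family by
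double covers branched within $S$ gives at least $2^{s-1}$ families with the
same moduli map. \'Etale twists show that the bound must depend on $g$.

(3) For $n\ge2$ the multiplicities are needed. Take a non-isotrivial stable
family of curves over $\BP^1$, many general translates $Y_i$ of it, and a base
change $Y$ of it that is singular wherever some $Y_i$ is. The products
$Y\times_{\BP^1}Y_i$ all degenerate over the same set.
\end{rem}

For fixed $(B,S)$, finiteness of the number of deformation types goes back to
Bedulev and Viehweg \cite{BV}. Kov\'acs and Lieblich \cite{KL} proved it with a
bound depending on $g$, $s$ and the Hilbert polynomial, and Shentu \cite{Sh}
has recently studied boundedness for more general polarized varieties. The idea
of deducing uniformity from a statement about fiber powers is due to Caporaso,
Harris and Mazur \cite{CHM}.

Our proof rests on two inputs. The first is the height inequality with
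truncated counting function conjectured by Vojta \cite{V}, for curves of fixed
genus (Theorem \ref{vojta}). We prove it with the arithmetic jets of Greenberg
and Buium \cite{Bu}. We learned that these can bound curves on varieties of
general type from \cite{E}, which treats surfaces and relies on estimates on
Witt jets by earlier authors. We have not had access to those estimates. We
therefore give a full proof, and claim no priority for Theorem \ref{vojta}.
The second input is an extension theorem for moduli maps (Proposition
\ref{ext}), obtained from a local form of the method of Viehweg and Zuo
\cite{VZ}.

Roughly speaking, $N$ families with the same discriminant have $N$ times the
height of one, but no more points of bad reduction. This contradicts the
height inequality unless they are algebraically dependent. The difficulty is
that $M$ contains products, so the families may differ only in a factor whose
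height is negligible compared with $s$. We isolate this factor by passing to a
canonical model, and apply the height inequality at its own scale. The
extension theorem shows that its degenerations cannot hide inside those of the
larger factor.

\section{Heights and moduli maps}

\begin{notation}\label{ultra}
Put $k=\ol\BQ$. Fix complex curves $B_1,B_2,\ldots$ of genus $g$ and a
non-principal ultrafilter. Statements about the index $j$ are meant for almost
all $j$. Let $\bK$ be the ultraproduct of the fields $K_j=\BC(B_j)$, and
$\bC\subset\bK$ the ultrapower of $\BC$. The $B_j$ define a curve $\bB$ over
$\bC$. Objects defined over a finitely generated subfield of $\bK$ specialize
to $K_j$, and any given constructible property is preserved.

For a projective $k$-variety $W$, a point $w\in W(\bK)$ is a sequence of maps
$w_j:B_j\to W$. Its height $h_L(w)$ with respect to a $\BQ$-line bundle $L$ is
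the hyperreal number $(\deg w_j^*L)_j$. For a point over a finite extension of
$\bK$ we divide by the degree of the extension. The letter $C$ denotes real
constants, and $O(1)$ a quantity bounded by a real constant.

Suppose that $w$ is generic over $k$. Then effective divisors have
non-negative height. If $L$ is big, then any other height of $w$, and the
number of points of $B_j$ that map into a given proper closed subset, are at
most $Ch_L(w)$, with $C$ independent of $w$.
\end{notation}

The following theorem is proved in Section \ref{witt}.

\begin{thm}\label{vojta}
Let $W$ be a smooth projective $k$-variety, $D$ a simple normal crossing (snc)
divisor, $H$ an ample divisor, and $\eps>0$ a real number. If $w\in W(\bK)$ is
generic over $k$ and $n_D(w)=(\#w_j^{-1}(D))_j$, then
$$h_{K_W+D}(w)\le n_D(w)+\eps h_H(w)+O(1).$$
\end{thm}

We call a map to $\ol M$ {\it liftable} if, \'etale locally, it is the moduli
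map of a stable family.

\begin{rem}\label{mono}
Let $Y$ be a smooth variety and $\vph:Y\to\ol M$ a morphism. \'Etale locally
on $\ol M$ we have $\ol\CM=[U/G]$ with $G$ finite. Let $\widetilde Y$ be the
normalization of $(Y\times_{U/G}U)_{\rm red}$. Then $G$ acts transitively on
the fibers of $\widetilde Y\to Y$. The quotients $[\widetilde Y/G]$ glue to a
stack $\CG\to Y$. For a prime divisor $\Gamma\subset Y$, let $r(\Gamma)$ be
the ramification index of $\widetilde Y$ over $\Gamma$. It does not depend on
the chart.

(1) The map $\vph$ is liftable exactly where $\widetilde Y\to Y$ is \'etale,
and there $\CG$ is a finite \'etale gerbe. By purity of the branch locus,
liftability can be checked in codimension one.

(2) The monodromy of a small loop on $\widetilde Y$ commutes with $G$, so it
is trivial as soon as it has a fixed point. Consider a disc in $Y$ that meets
the dense open set over which $(Y\times_{U/G}U)_{\rm red}$ is \'etale. If
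$\vph$ restricts on the disc to the moduli map of a stable family, then small
circles in the disc have trivial monodromy.

(3) If $Y=B$, the stable families with a given liftable moduli map are the
sections of the gerbe $\CG$. There are at most $a^{2g}$ of them, where $a$
bounds the orders of the stabilizers of $\ol\CM$.
\end{rem}

\begin{prop}\label{ext}
Let $Y$ be a smooth complex variety, $D$ an snc divisor, and
$\vph:Y\dashrightarrow\ol M$ a rational map. Suppose that at the generic point
of every prime divisor not contained in $D$, the map $\vph$ takes values in
$M$ and is liftable. Then $\vph$ is a morphism.
\end{prop}

\begin{proof}
(1) For sufficiently divisible $m$, the sheaves $f_*\omega^{[m]}$ form a
vector bundle on $\ol\CM$. A power $\lambda^N$ of its determinant $\lambda$
descends to a very ample line bundle on $\ol M$ \cite{Ko,KP}. Let $R$ be the
rank along the image of $Y$. We work on a small polydisc with coordinates
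$z_i$, and enlarge $D$ to $\{\prod z_i=0\}$. Write $\vph=(s_0:s_1:\ldots)$
with holomorphic functions that have no common factor. We must show that they
have no common zero.

On a dense open set, lift $\vph$ locally to a smooth family $X\to Y$. The
$s_i$ determine a frame of $\lambda^N$, and hence a frame $\ell$ of $\lambda$
up to a root of unity. Under
$\det f_*\omega^m\subset(f_*\omega^m)^{\otimes R}$, the frame $\ell$ becomes a
relative $m$-canonical form $\sigma$ on the $R$-fold fiber power $X^R$. Let
$\psi:Z\to X^R$ resolve the cover obtained by extracting
$\tau_0=\sigma^{1/m}$. Generically, the primitive middle cohomology of
$q:Z\to Y$ is a polarized variation of Hodge structure of weight $\nu=nR$. Let
$\theta$ be its Higgs field on the Hodge bundles $E^{a,b}$, and put
$$\tau_b=\theta^b\tau_0\in E^{\nu-b,b}\otimes\Omega_Y^{\otimes b},
\qquad \|\tau\|^2=\sum\nolimits_{b=0}^{\nu}\|\tau_b\|^2.$$
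We use the Hodge metric, and the Poincar\'e metric on the complement of $D$.
The Hodge norms of the $\tau_b$ are intersection numbers, so they do not
depend on the resolution. Two lifts of $\vph$ are generically \'etale locally
isomorphic. Hence $\|\tau\|$ is well defined on a dense Zariski open set.

For a tangent vector $\xi$, Griffiths' curvature formula bounds the curvature
of $E^{\nu-b,b}$ on $\tau_b$ from above by
$\|\theta_\xi\tau_b\|^2\le|\xi|^2\|\tau_{b+1}\|^2$. The Poincar\'e metric has
bounded curvature. Therefore
$$u=\log\|\tau\|^2-C\sum\nolimits_i\log\log|z_i|^{-2}$$
is plurisubharmonic for large $C$.

(2) We claim that $\|\tau\|$ grows at most like a power of a logarithm at a
general point of any prime divisor $\Gamma$. There we may assume that $Z$ is
log smooth over $(Y,\Gamma)$. By Steenbrink and Schmid \cite{St,Sc}, sections
of $R^bq_*\Omega^{\nu-b}_{Z/Y}(\log)$ have at most such growth.

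If $\Gamma\not\subset D$, the family is smooth along $\Gamma$. Multiplication
by $\tau_0$ gives maps
$$\psi^*\big(\Omega^{\nu-b}_{X^R/Y}\otimes\omega_{X^R/Y}^{-1}\big)
\longrightarrow\Omega^{\nu-b}_{Z/Y}(\log).$$
They respect the Koszul sequences, and so commute with the Kodaira--Spencer
maps; this is the construction of \cite{VZ}. Thus $\tau_b$ is the image of the
$b$-th iterated Kodaira--Spencer class of a smooth family. It is a section of
$R^bq_*\Omega^{\nu-b}_{Z/Y}(\log)\otimes\Omega_Y^{\otimes b}$, without poles.

If $\Gamma\subset D$, pass to a cover, ramified along $\Gamma$, over which the
family extends to a stable family. Then $\ell$ remains a frame, and $X^R$
together with the fiber over $\Gamma$ is a log canonical pair. So $\tau_0$ is
a section of $q_*\Omega^\nu_{Z/Y}(\log)$. The Higgs field has logarithmic
poles, and $dz_i/z_i$ has Poincar\'e norm $O(|\log|z_i||)$. This proves the
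claim.

Consequently $u$ extends as a plurisubharmonic function in codimension one,
and then everywhere. In particular it is locally bounded above.

(3) On a chart of $\ol\CM$ with a frame $\ell$, the integral of
$|\sigma|^{2/m}$ over the smooth locus of a fiber is positive and lower
semicontinuous. Since $\ol M$ is compact, for some $c>0$ we obtain
$$c\Big(\sum|s_i|^2\Big)^{-1/(Nm)}\le\|\tau_0\|^2
\le C\prod\nolimits_i\big|\log|z_i|\big|^{C}.$$
On a general line through a common zero of the $s_i$, the left side would grow
like a power. So there is no common zero.
\end{proof}

We also need a stack version of Viehweg's hyperbolicity conjecture.

\begin{prop}\label{pair}
Let $F_0$ be a finitely generated field over $k$, and $V\subset M_{F_0}$ a
geometrically integral subvariety of positive dimension. There is a projective
klt pair $(V',\Theta')$ with $\Theta'\ge0$, birational to $V$ and mapping to
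$\ol M$, such that:

(1) $K_{V'}+\Theta'$ is big.

(2) At the generic point of every prime divisor not in $\Theta'$, the map
takes values in $M$ and is liftable.

(3) Every prime divisor $\Gamma$ on a smooth model of $V'_{\ol F_0}$ whose
generic point maps to $M$ has log discrepancy at least $1/r(\Gamma)$.

These properties persist under general specialization.
\end{prop}

\begin{proof}
Take the reduced preimage in $\ol\CM$ of the closure of $V$. Let $\CV$ be a
log resolution of it by blow-ups, with snc boundary $\CD$ over
$\ol\CM\sm\CM$. We first show that $K_\CV+\CD$ is big, working over $\BC$.

The frame bundle $Y$ of $f_*\omega^m$ over $\CV\sm\CD$ is a smooth
quasi-projective variety, and it carries a smooth family. By Campana
\cite{Ca}, $Y$ has a {\it core}. This is a fibration with special very general
fibers and orbifold base of general type, which factors through every
fibration with special fibers. By Taji \cite{T}, smooth families of
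canonically polarized manifolds over special quasi-projective manifolds are
isotrivial. So $Y\to V$ factors through the core. On the other hand, the
general fibers of $Y\to V$ are finite quotients of a general linear group,
hence special. Thus $Y\to V$ is the core. This means that the rational
pluricanonical forms of $V$ whose pull-backs to $Y$ are regular, with
logarithmic poles at infinity, have maximal Iitaka dimension. The frame bundle
extends smoothly over $\CV$, so these forms are sections of multiples of
$K_\CV+\CD$.

Let $V'$ be the coarse space of $\CV$. Define $\Theta'$ by requiring that
$K_{V'}+\Theta'$ pull back to $K_\CV+(1-\eta)\CD$, for a small rational
$\eta>0$. The pair is klt, and (1) and (2) hold. In (3), the log discrepancy
is $1/r(\Gamma)$ times that of a divisor over a smooth chart of $\CV\sm\CD$,
and the latter is a positive integer. The last assertion follows by spreading
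out $\CV$.
\end{proof}

\section{Proof of Theorem \ref{mt}}

\begin{setup}\label{setup}
Suppose that the theorem is false. Then there are curves $B_j$ of genus $g$,
each carrying at least $j$ stable families that have a common discriminant
$\Delta_j$ and pairwise different deformation types. By Remark \ref{mono}(3),
the number of their moduli maps tends to infinity. The ultraproduct of the
sets of moduli maps is an infinite set $\Sigma\subset M(\bK)$.

Choose an irreducible closed $V\subset M_\bK$ of minimal dimension that meets
$\Sigma$ in an infinite set, and replace $\Sigma$ by $\Sigma\cap V$. Proper
closed subsets of $V$ contain only finitely many points of $\Sigma$. So $V$ is
geometrically integral and of positive dimension. Being an infinite
ultraproduct of finite sets, $\Sigma$ is uncountable. Hence all but countably
many of its points are generic over any given countable field of definition of
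$V$. Fix such a field $F_0\subset\bK$, finitely generated over $k$. Points of
$\Sigma$ will be called {\it independent} if they form a generic point of a
power of $V$ over $F_0$.

Let $(V^c,\Theta^c)$ be the canonical model \cite{BCHM} of the pair in
Proposition \ref{pair}. Every prime divisor of $V^c$ comes from one of $V'$,
and log discrepancies do not decrease on passing to $V^c$. So properties (2)
and (3) hold for $(V^c,\Theta^c)$ as well.

We use three facts about stable pairs \cite{Ko,KP,PX}.
\begin{itemize}
\item[(a)] Over $\ol F_0$, the pair $(V^c,\Theta^c)$ is a base change of the
generic fiber of a stable family $(\CY,\Theta)\to T_0$ of maximal variation,
with $T_0$ smooth and projective over $k$.
\item[(b)] Since the variation is maximal and the generic fiber is klt,
$L=K_{\CY/T_0}+\Theta$ is big.
\item[(c)] Fiber powers and base changes of stable families are stable. Over a
smooth base, the total space stays log canonical when the pull-back of an snc
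divisor is added to its boundary.
\end{itemize}
Fix the isomorphism in (a), taking $\ol F_0$ inside an algebraic closure of
$\bK$. A point $x\in\Sigma$ that is generic over $F_0$ then gives a generic
point of $\CY$. We put $\hh(x)=h_L(x)\ge0$.
\end{setup}

The height $\hh(x)$ may be negligible compared with the height of $x$ in
$\ol M$, and with that of the parameters of $V$. So we first construct a model
of $V$ whose parameters are controlled by $\hh$.

Embed $V^c$ in $\BP^{r-2}$ by the complete linear system of a multiple of
$K_{V^c}+\Theta^c$. Independent points $x_1,\ldots,x_r$ form a projective
frame, and hence determine coordinates. Consider the Hilbert points, in these
coordinates, of $V^c$ and of the reduced divisors on which $\Theta^c$ has a
given coefficient. They generate over $k$ a subfield
$$F_1\subset F=F_0(x_1,\ldots,x_r),$$
to which $(V^c,\Theta^c)$ descends. Take a log resolution over $F_1$ and spread
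it out. We get a smooth projective morphism $X\to T$ of smooth $k$-varieties
with $k(T)=F_1$. It comes with a relative snc divisor $E=\sum E_i$, made up of
the exceptional divisors and the transform of the support of $\Theta^c$. Put
$\Psi=\sum a_iE_i$, where $a_i>0$ is the log discrepancy of $E_i$.

The inclusion $F_1\subset\bK$ is a point $t\in T(\bK)$. Every $x\in\Sigma$
that is generic over $F$ gives a generic point of $X$ above $t$, which we again
call $x$. Fix a compactification $\ol X\to\ol T$, with $\ol T$ smooth and
$D_T=\ol T\sm T$ snc. The whole construction takes place over the abstract
field $F_0(V^r)$. So the constants below do not depend on the choice of
$x_1,\ldots,x_r$.

\begin{lem}\label{frame}
Put $\hh_0=\hh(x_1)+\ldots+\hh(x_r)$.

(1) Any given height of $t$ on $\ol T$ is at most $C\hh_0$, and any given
height of $x$ on $\ol X$ is at most $C(\hh_0+\hh(x))$.

(2) For every $N$, the fiber power $X_T^N$ has a smooth projective
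compactification $W$, in which the complement $D$ of $(X\sm E)_T^N$ is snc,
with the following property. Let $x_1,\ldots,x_r,y_1,\ldots,y_N$ be
independent, and let $S'_j\subset B_j$ be finite sets outside which $t_j$ maps
to $T$. Then $y=(y_1,\ldots,y_N)$ satisfies
$$h_{K_W+D}(y)\ge\sum_i\hh(y_i)+\sum_i\sum_{p\notin S'_j}\ord_py_i^*\Psi
-C\hh_0,$$
where $C$ does not depend on $N$.
\end{lem}

\begin{proof}
(1) Write $L$ as the sum of an ample and an effective divisor. This shows that
the sum of its pull-backs to a fiber power of $\CY$ over $T_0$ is big. The
Hilbert points above, and the coordinates of $x$, depend only on the pointed
pair. Hence $F_1\subset k(\CY^r_{T_0})$ and
$F_1(x)\subset k(\CY^{r+1}_{T_0})$. Now apply Notation \ref{ultra}.

(2) The variation is maximal and automorphism groups are finite. So, after
shrinking $T$ once and for all, there is a finite \'etale Galois cover
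$T'\to T$, mapping to $T_0$, over which our identifications give a birational
morphism
$$X\times_TT'\longrightarrow\CY\times_{T_0}T'.$$
It pulls $L$ back to $K_{X/T}+E-\Psi$. Choose $W\to\ol T$ so that the
normalization $W'$ of $W$ in $X_T^N\times_TT'$ maps to $\CY^N_{T_0}$. To do
this, take the graph of all the conjugate maps, divide by the Galois group, and
resolve.

Let $L_i$ be the pull-back of $L$ from the $i$-th factor. Identifying rational
forms defines a $\BQ$-divisor on $W'$,
$$\Psi_N=(K_W+D)-(K_{\ol T}+D_T)-\sum\nolimits_iL_i.$$
Over $T$ it is the sum of the $N$ pull-backs of $\Psi$. Along a divisor over
$D_T$, its coefficient is the logarithmic order of vanishing of a product of
local generators of $K_{\ol T}+D_T$ and the $L_i$. This order is non-negative
by (c), applied to an snc compactification of $T'$ that maps to $\ol T$ and
$T_0$. So $\Psi_N$ is effective. Take degrees along $y$, and use (1) for
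$K_{\ol T}+D_T$.
\end{proof}

We now bring in the common discriminant. By Propositions \ref{ext} and
\ref{pair}(2), the map $\vph:X_F\dashrightarrow\ol M_F$ is a morphism. Choose
a line bundle $A$ on $\ol M$ such that $\CI\otimes A$ is globally generated.
Let $b$ be the degree of $E+\vph^*A$ on $X_F$, for a fixed polarization of
$X/T$.

The effective divisors of degree at most $b$ in the fibers of $X\to T$ are
parametrized by a projective $T$-scheme. So for large $r'$, the tuples that
lie on no such divisor form a dense open set $\Omega\subset X_T^{r'-r}$. For
independent $x_1,\ldots,x_{r'}$, let $S'_j\subset B_j$ be the set of points
that $(x_{r+1},\ldots,x_{r'})$ does not map into $\Omega$. By Lemma
\ref{frame}(1),
\begin{equation}\label{small}
\#S'_j\le C\big(\hh(x_1)+\ldots+\hh(x_{r'})\big).
\end{equation}
This set need not contain the support of $\Delta_j$. Let
$\CX\to B_j\sm S'_j$ be the pull-back of $X\to T$ by $t_j$. Apply Proposition
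\ref{ext} with $D$ the union of $E$ and finitely many fibers. It shows that
$\vph$ specializes to a morphism $\vph:\CX\to\ol M$. Let $Z\subset\CX$ be the
union of those components of $\vph^{-1}(\ol M\sm M)$ that dominate $B_j$.

\begin{lem}\label{local}
Let $x\in\Sigma$ be generic over $F$, and let $p\in B_j\sm S'_j$.

(1) $x_j(p)\notin Z$.

(2) $\vph$ is liftable on $\CX\sm E$.

(3) If $x_j(p)\in E$, then $\ord_px_j^*\Psi\ge1$.
\end{lem}

\begin{proof}
(1) Let $z_0$ be a parameter at $p$. Write $\vph^{-1}\CI=z_0^a\CI'$, where
$\CI'$ does not vanish identically on the irreducible fiber $\CX_p$. The zeros
of $\CI'$ on $\CX_p$ lie on a divisor of class $\vph^*A$. By the definition of
$\Omega$, one of the sections $x_{r+1},\ldots,x_{r'}$, say $x'$, meets $\CX_p$
outside this divisor and outside $E$. The discriminant of $x'$ is $\Delta_j$,
so $\ord_p\Delta_j=a$. Since $x$ has the same discriminant, $\CI'$ does not
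vanish at $x_j(p)$. But $\CI'$ vanishes on $Z$.

(2) The section $x'$ is transversal to $\CX_p$, misses $E$ at $p$, and carries
a stable family. Near $x'(p)$ the only possible branch divisor is $\CX_p$. So
$r(\CX_p)=1$ by Remark \ref{mono}(2). This holds for every $p$, and purity
gives the claim.

(3) Let $E_1,\ldots,E_l$ be the branches of $E$ at $x_j(p)$, and
$m_i=\ord_px_j^*E_i$. A small circle around $p$ maps to a loop that winds once
around $\CX_p$ and $m_i$ times around $E_i$. Its monodromy is trivial, because
$x$ carries a stable family. By (2), the monodromy of the loop that winds only
$m_i$ times around each $E_i$ is also trivial.

On the geometric generic fiber of $\CX$, consider the monomial valuation with
weights $m_i$ along the corresponding stratum of $E$. Write it as
$d\cdot\ord_\Gamma$. The triviality just shown says that $r(\Gamma)$ divides
$d$. By (1), the generic point of the stratum maps to $M$. Proposition
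\ref{pair}(3) now shows that the log discrepancy of the valuation is at least
$1$. This log discrepancy is $\sum a_im_i=\ord_px_j^*\Psi$.
\end{proof}

\begin{lem}\label{bounded}
We have $\hh(x)=O(1)$ for every $x\in\Sigma$ that is generic over $F_0$.
\end{lem}

\begin{proof}
Include $x$ among $r'+N$ independent points. List them in order of increasing
$\hh$ as $x_1,\ldots,x_{r'},y_1,\ldots,y_N$, and put $\hh=\sum\hh(y_i)$. Then
$\sum\hh(x_a)\le r'\hh/N$. Lemma \ref{local}(3) gives
$$n_D(y)\le\#S'_j+\sum_i\sum_{p\notin S'_j}\ord_py_i^*\Psi.$$
The point $y\in W(\bK)$ is generic over $k$. We combine Theorem \ref{vojta}
with Lemma \ref{frame} and \eqref{small}. The terms involving $\Psi$ cancel,
and we are left with
$$\hh\le\frac{Cr'}{N}\,\hh+\eps C_N\hh+O(1),$$
where $C$ and $r'$ do not depend on $N$. Take first $N$ large and then $\eps$
small. It follows that $\hh=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
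(1) Fix independent $x_1,\ldots,x_{r'}$. By Lemma \ref{bounded} and
\eqref{small}, the sets $S'_j$ have bounded cardinality. They define a finite
set $S'\subset\bB(\bC)$. Since $\Sigma$ is uncountable, it has an infinite
subset $\Sigma'$ of points, generic over $F$, whose heights on $\ol X$ have a
common real bound. These are morphisms $\bB\to\ol X$ of bounded degree that
lift $t$, so they are points of a $\bC$-scheme of finite type.

In this scheme choose an irreducible locally closed subvariety $P$ of minimal
dimension that contains infinitely many points of $\Sigma'$. Shrinking $P$
discards only finitely many of them. So we may assume that $P$ is smooth and
affine. We may also assume that the reduced set
$$\Gamma=(P\times S')\cup\{(x,p):\ p\notin S',\ x(p)\in E\}
\subset P\times\bB$$
is finite and \'etale over $P$.

The preimage of $\ol M\sm M$ under $P_\bK\to X_\bK\to\ol M$ is a proper closed
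subset. Let $Z_j\subset P_j\times B_j$ be the closure of its specialization.
The preimage lies in a hypersurface $\sum c_iu_i=0$, where the
$u_i\in\CO(P)$ are linearly independent over $\bC$ and $c_i\in\bK$. For
$p\in S'$, rescale the $c_i$ so that they are regular at $p$ and do not all
vanish there. Evaluating at $p$ gives a hypersurface of $P$ whose
specialization contains the fiber of $Z_j$ over $p$. We remove these finitely
many hypersurfaces from $P$.

(2) Choose a set $\Xi\subset\Sigma'\cap P$ of $a^{2g}+1$ points, with $a$ as
in Remark \ref{mono}(3). Fix an index $j$ for which they are distinct and for
which everything above holds. For $x\in\Xi$, the curve $\{x_j\}\times B_j$
misses $Z_j$. Over $S'_j$ this holds by construction, and elsewhere by Lemma
\ref{local}(1). So we may remove the projection of $Z_j$ from $P_j$.

The induced map $\Phi:P_j\times B_j\dashrightarrow\ol M$ is a morphism over
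$B_j\sm S'_j$. It is liftable off $\Gamma_j$ by Lemma \ref{local}(2), and it
takes values in $M$ off finitely many divisors $P_j\times\{p\}$. Proposition
\ref{ext}, applied near $P_j\times S'_j$, shows that $\Phi$ is a morphism. For
$x\in\Xi$, the curve $\{x_j\}\times B_j$ meets every component of the smooth
divisor $\Gamma_j$ transversally, and it carries a stable family. By Remark
\ref{mono}, $\Phi$ is liftable everywhere.

Let $S$ be the support of $\Delta_j$. The points of $P_j$ for which $\Phi$ does
not map $B_j\sm S$ into $M$ form a closed set that avoids $\Xi$. We remove this
set too.

(3) We now have a finite \'etale gerbe $\CG$ over $P_j\times B_j$. The
projection to $P_j$ is smooth and proper. Hence the sections of $\CG$ over its
fibers form a proper \'etale stack over $P_j$. Every connected component of
this stack is smooth and surjects onto $P_j$. By Remark \ref{mono}(3), there
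are at most $a^{2g}$ components. So two of our original families, with
different moduli maps in $\Xi$, lie in the same component. Choose an
irreducible quasi-projective variety that surjects onto it. Pulling back the
universal family shows that these two families are of the same deformation
type. This contradicts Setup \ref{setup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lef}]
Let $\mathcal J$ be the zeroth Fitting ideal on $\ol\CM$ of the direct image of
the structure sheaf of the relative singular scheme. Its zero set is the
boundary, and it has order $1$ at every critical value of a Lefschetz
fibration. Let $\CI$ be the ideal of invariant sections of $\mathcal J^{a!}$.
Taking elementary symmetric functions of the orbits of local sections, we see
that $\CI$ has order $a!\cdot\ord\mathcal J$ along every arc in $\ol\CM$. So
the discriminant is $a!$ times the set of critical values, and Theorem
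\ref{mt} applies.
\end{proof}

\section{Height bounds from Witt jets}\label{witt}

It remains to prove Theorem \ref{vojta}. The notation of the last section is no
longer in force. For a smooth projective curve $B$, put
$\chi(B)=\max\{0,2g(B)-2\}$.

\begin{prop}\label{key}
Let $R$ be a finitely generated domain of characteristic zero. Let
$X\to\Spec R$ be smooth and projective, with geometrically integral fibers of
dimension $n\ge1$ and relative canonical bundle $K$. Let $H$ be very ample and
$\eps>0$ rational. After localizing $R$, there are constants $c$ and $\delta$
with the following property. For every homomorphism $R\to\BC$ and every
non-constant map $f:B\to X_\BC$, either
$$\deg f^*K\le2\eps\deg f^*H+c\,\chi(B),$$
or $f(B)$ lies in a member of $|\delta H|$.
\end{prop}

The proof adapts three known techniques to Witt jets. They are Demailly's
construction of jet differentials \cite{D} (see \cite{Cad} for an algebraic
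version), Siu's differentiation by vector fields of low pole order, and
Faltings' product theorem \cite{F}.

\subsection{Witt jet differentials}
After localizing $R$, we make two choices.

(i) We choose a birational morphism $\rho:X'\to X$, with $X'$ smooth and
projective over $R$, such that $\rho^*\Omega_X$ has a full flag of subbundles.
Its quotients $L_1,\ldots,L_n$ satisfy $\sum L_i=\rho^*K$. We also choose $H'$
very ample on $X'$, and $b$ such that $b\rho^*H-H'$ is effective.

Let $|\cdot|$ be a norm on the group of formal combinations of the $L_i$, $H'$
and $\rho^*H$. Uniformly on the geometric fibers of $X'$, we have
\begin{equation}\label{lip}
|h^i(N)-h^i(N')|\le C|N-N'|\,(1+|N|+|N'|)^{n-1}.
\end{equation}
To see this, write each generator as a difference of very ample bundles, and
choose $n$ members of each of these, all transversal over $R$. Restriction
sequences and induction on the dimension give
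$h^i(Y,N)\le C(1+|N|)^{\dim Y}$ on each intersection $Y$. One more application
of these sequences gives \eqref{lip}.

(ii) We choose a divisor $G\in|b'H|$ and \'etale coordinates $x_1,\ldots,x_n$
on $U=X\sm G$, such that $K$ and $H$ are trivial on $U$. Cover $X$ by finitely
many affine open sets that have \'etale coordinates $y_i$ and trivialize $K$
and $H$. Let $\gamma$ be a local equation of $G$, and $\partial^\beta$ the
divided derivatives with respect to $x$. After replacing $G$ by a multiple, we
may assume that the following functions are regular: the $\gamma x_i$; the
$\gamma^{|\beta|}\partial^\beta\phi$ for $\phi$ regular; and the
$\gamma^{|\beta|}\partial^\beta\phi/\phi$ for $\phi$ a transition function of
$K$ or $H$ with respect to $U$. Indeed, the coefficients of
$x(y+\eta)-x(y)$ have poles of order linear in their degree, and the linear
part is invertible over $U$. The inverse series then has the same property.

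Let $\BF=\ol\BF_p$, and let a homomorphism $R\to\WW(\BF)$ to the ring of Witt
vectors be given. For $m\ge1$, the jet space $J^mX$ is the $\BF$-scheme with
$$J^mX(A)=X(\WW_{m+1}(A)).$$
It is affine over $X_\BF$; let $\CA$ be its sheaf of algebras. There is a
universal homomorphism $u:\CO_X\to\WW_{m+1}(\CA)$. The kernel of
$\WW_{m+1}(A)\to A$ has zero $(m+1)$-th power. So if we write
$u(y_i)=(y_i,y_{i1},\ldots,y_{im})$, then locally $\CA=\CO[y_{ij}]$.

Give $y_{ij}$ the weight $jp^j$, and let $\CA_d$ be the sheaf of polynomials
of weight at most $d$. Let $\CS$ be the set of Witt vectors whose $j$-th
component lies in $\CA_{jp^j}$ for all $j$. It is a subring, because Witt
addition is isobaric and
$$V^i[\phi]\cdot V^j[\psi]=V^{i+j}[\phi^{p^j}\psi^{p^i}].$$
It contains the $u(y_i)$. By formal \'etaleness it contains $u(\CO_X)$. Hence
$\CA_d$ does not depend on the coordinates.

The $j$-th component of $u(\phi)$ is
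$\sum_i(\partial\phi/\partial y_i)^{p^j}y_{ij}$ plus a polynomial in the
variables of lower level. Order the monomials lexicographically by their
degrees in the levels $m,\ldots,1$. This gives a filtration of $\CA_d$ with
quotients
\begin{equation}\label{gr}
\bigotimes\nolimits_{j=1}^m\Sym^{l_j}({\rm Fr}^{j*}\Omega_X),
\qquad\sum jp^jl_j\le d,
\end{equation}
where ${\rm Fr}$ is the absolute Frobenius. The construction is functorial in
$X$.

Put $q=nm+1$, $\ \sigma_m=1+\frac12+\ldots+\frac1m$, $\ \lambda=d\sigma_m/q$
and $\CN=\lambda(\eps H-K)$.

\begin{lem}\label{exist}
There is an $m$, independent of $p$ and of $R\to\WW(\BF)$, such that
$H^0(X_\BF,\CA_d\otimes\CN)\ne0$ for all large and sufficiently divisible $d$.
\end{lem}

\begin{proof}
Put $a=\eps\lambda/b$. It suffices to find a section of
$\rho^*\CA_d\otimes(aH'-\lambda\rho^*K)$. By \eqref{gr}, this bundle has a
filtration whose quotients are the line bundles
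$$N_l=aH'+\sum_i\Big(\sum_jp^jl_{ij}-\lambda\Big)L_i,
\qquad\sum_{i,j}jp^jl_{ij}\le d.$$
The function $h^0-h^1$ is superadditive in exact sequences. So it is enough
that its mean over the $N_l$ be positive.

As $d\to\infty$, the points $(jp^jl_{ij}/d)$ equidistribute in the standard
simplex of dimension $nm$. A uniform point of this simplex can be written as
$(e_{ij}/e)$. Here the $e_{ij}$ are all but one of $q$ independent standard
exponential variables, and their total sum $e$ is independent of the point.
The coefficient of $L_i$ becomes $d\zeta_i$, where
$$e\zeta_i=\sum\nolimits_j(e_{ij}-1)/j-(\sigma_m/q)(e-q).$$
The right side is bounded in $L^n$ independently of $m$, by the
Marcinkiewicz--Zygmund inequality. Hence $\|\zeta_i\|_{L^n}\le C/q$. Comparing
$N_l$ with $aH'$ by \eqref{lip}, we find that the mean is at least
$$(d/q)^n\Big(\frac{(\eps\sigma_m/b)^n}{n!}
-C(1+\eps\sigma_m/b)^{n-1}\Big)-o(d^n).$$
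Since $\sigma_m\to\infty$, this is positive for large $m$.
\end{proof}

Fix this $m$. From now on constants may depend on $m$, but not on $p$ or $d$.
Fix a nonzero section $s$ of $\CA_d\otimes\CN$, and regard it as a function on
$J^mU$.

The formal group of $\WW_{m+1}^n$ acts on $J^mU$ by the translations
$x\mapsto x+\xi$, where $\xi_i=(\xi_{i0},\ldots,\xi_{im})$. Write
$$s(x+\xi)=\sum\nolimits_\alpha D_\alpha s\cdot\xi^\alpha,
\qquad\|\alpha\|=\sum\nolimits_{i,j}p^j\alpha_{ij}.$$
The group law is isobaric. So $D_\beta D_\alpha$ is a linear combination of the
$D_{\alpha'}$ with $\|\alpha'\|=\|\alpha\|+\|\beta\|$.

\begin{lem}\label{der}
The function $D_\alpha s$ is a section of
$\CA_d\otimes\CN\big((m+1)\|\alpha\|G\big)$.
\end{lem}

\begin{proof}
Since $([\gamma]-u(\gamma))^{m+1}=0$, we have $[\gamma]^{m+1}\in u(\gamma)\CS$.
Substitute $\xi_i=[\gamma]^{m+1}\xi'_i$, that is,
$\xi_{ij}=\gamma^{(m+1)p^j}\xi'_{ij}$. The translate of $u(\phi)$ is
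$\sum_\beta u(\partial^\beta\phi)\xi^\beta$. By (ii), its $j$-th component is a
power series in the $\xi'_{ij'}$ with coefficients in $\CA_{jp^j}$. Also by
(ii), a transition function of $\CN$ gets multiplied by a power series in the
$\xi'_{i0}$ with regular coefficients. Hence $s(x+\xi)$ is a power series in
$\xi'$ with coefficients in $\CA_d\otimes\CN$.
\end{proof}

\subsection{The multiplicity estimate}

\begin{lem}\label{mult}
For every $\kappa>0$ there is a constant $C_\kappa$ with the following
property. Let $p>C_\kappa$, and let $Y\subset J^mU$ be an irreducible set on
which all $D_\alpha s$ with $\|\alpha\|<\kappa d$ vanish. Then the image of $Y$
in $X_\BF$ lies in a proper subvariety of degree at most $C_\kappa$.
\end{lem}

\begin{proof}
(1) Let $N=n(m+1)=\dim J^mU$ and $\eta=\kappa d/(N+1)$. For $0\le i\le N$,
consider the common zero set of the $D_\alpha s$ with $\|\alpha\|\le i\eta$.
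Choose nested irreducible components of these sets, all containing $Y$. They
have dimension less than $N$, so two consecutive ones coincide. Call this
component $Z$, and let $c\ge1$ be its codimension. Taking general linear
combinations of the equations of the larger zero set, we obtain functions
$g_1,\ldots,g_c$ with two properties. They form a regular sequence in the local
ring $\CO_Z$ of $J^mU$ along $Z$. And $D_\beta g_i$ vanishes on $Z$ whenever
$\|\beta\|\le\eta$. Let $\ell$ be the length of $\CO_Z/(g_1,\ldots,g_c)$.

(2) We bound $\ell$ from above. For a set $I$ of indices $(i,j)$, put
$w(I)=\prod_{(i,j)\in I}p^j$. Let $w_0$ be this product over all $N$ indices.
Filter $\CR=\CO(J^mU)$ by the spaces $\CR_t=H^0(X_\BF,\CA_t(tG))$. By
\eqref{lip} and \eqref{gr}, $\dim\CR_t\le Ct^N/w_0$ for large $t$. By Lemma
\ref{der}, the $g_i$ lie in $\CR_{d'}$ with $d'\le Cd$. The components
$x_{ij}$ of $u(x_i)\in[\gamma]^{-m-1}\CS$ lie in $\CR_{(m+1)p^j}$.

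Let $h_i(t)$ be the dimension of the image of $\CR_t$ in
$\CO_Z/(g_1,\ldots,g_i)$. Since $g_{i+1}$ is not a zero divisor there,
$h_{i+1}(t)\le h_i(t)-h_i(t-d')$. For $t$ divisible by $d'$, summing over
$t+d',\ldots,2t$ gives $h_{i+1}(t)\le(d'/t)h_i(2t)$. Hence
$$h_c(t)\le Cd^ct^{N-c}/w_0.$$

Let $Z_j$ be the closure of the image of $Z$ in $J^jU$, where $J^0U=U_\BF$,
and let $c_j$ be its codimension. Choose a transcendence basis of $\BF(Z)$
among the $x_{ij}$, level by level. Let $I$ be the set of the remaining
indices. It has $c_j$ elements of level at most $j$. Multiply forms of degree
$t$ on $Z_0$ by monomials in the basis elements of positive level. This shows
that, for large $t$, the image of $\CR_t$ in $\BF(Z)$ has dimension
$$h_Z(t)\ge C^{-1}\deg Z_0\cdot t^{N-c}\,w(I)/w_0.$$
A composition series of $\CO_Z/(g_1,\ldots,g_c)$ gives
$h_c(t+t_0)\ge\ell\,h_Z(t)$ for some fixed $t_0$. Letting $t\to\infty$, we get
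\begin{equation}\label{upper}
\ell\cdot\deg Z_0\cdot w(I)\le Cd^c.
\end{equation}

(3) We bound $\ell$ from below. At a general closed point $z\in Z$, the
$\xi_{ij}$ are formal coordinates via $\xi\mapsto z+\xi$. Let $\partial_{ij}$
be the corresponding invariant vector fields, and $E_j$ the span at $z$ of
those of level at most $j$. Choose, level by level, a set $I'$ of $c$ indices
whose vector fields form a basis modulo $T_zZ$. It has
$c'_j=\dim E_j/(E_j\cap T_zZ)$ elements of level at most $j$. The projection
maps $E_j$ isomorphically to the tangent space of $J^jU$, and it maps
$E_j\cap T_zZ$ into the tangent space of $Z_j$. Hence $c'_j\ge c_j$.

The formal slice on which $\xi_{ij}=0$ for $(i,j)\notin I'$ is transversal to
$Z$. Since complete intersections are Cohen--Macaulay, $\ell$ is the colength
of $(g_1,\ldots,g_c)$ on this slice. There the $g_i$ involve only monomials
$\xi^\beta$ with $\|\beta\|>\eta$. Therefore $\ell\ge\eta^c/(c!\,w(I'))$.
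Together with \eqref{upper}, this gives a constant $C_\kappa$ with
$$\deg Z_0\cdot p^{\sum_{j<m}(c'_j-c_j)}
=\deg Z_0\cdot w(I)/w(I')\le C_\kappa.$$
For $p>C_\kappa$ we conclude that $c'_0=c_0$ and $\deg Z_0\le C_\kappa$.

(4) It remains to exclude $c_0=0$. In that case $c'_0=0$, so all the
$\partial_{i0}$ preserve the ideal of $Z$. So do their $p$-th powers. Now
$\partial_{ij}^p=\partial_{i,j+1}$. Indeed, by homogeneity the invariant
derivation $\partial_{ij}^p$ is a constant multiple of $\partial_{i,j+1}$. The
constant is $-(p-1)!=1$, because $\partial_{ij}x_{ij}=1$ and
$\partial_{ij}x_{i,j+1}=-x_{ij}^{p-1}$. Thus all the $\partial_{ij}$ are
tangent to $Z$, which contradicts $c\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $c=q/\sigma_m=d/\lambda$ and $\kappa=\eps/((m+1)b'c)$. Take an integer
$\delta\ge\max\{b',C_\kappa\}$. Suppose that $f$ violates the inequality, and
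that $H^0(X,\delta H)\to H^0(B,\delta f^*H)$ is injective.

Spread $f$ out over a finitely generated $R$-algebra, smooth over
$\mathbb Z$, so that $B$ is smooth and the map on sections is injective on
every fiber. Choose an $\ol\BF_p$-point with $p>C_\kappa$, and lift it to
$\WW(\ol\BF_p)$. We obtain a morphism $J^mB\to J^mX$.

For $\|\alpha\|<\kappa d$, the failure of the inequality gives
$$\deg f^*\CN\big((m+1)\|\alpha\|G\big)+d\,\chi(B)<0.$$
For the curve $B$, the quotients \eqref{gr} are powers of $K_B$ with exponent
at most $d$. So by Lemma \ref{der}, the pull-back of $D_\alpha s$ is a section
of a bundle on $B_\BF$ that is filtered by line bundles of negative degree. It
therefore vanishes. By Lemma \ref{mult}, $f(B_\BF)$ lies in a proper
subvariety of degree at most $\delta$, and hence in a member of $|\delta H|$.
This contradicts the injectivity.
\end{proof}

\subsection{Proof of Theorem \ref{vojta}}
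(1) Suppose first that $D=0$. Let $Y$ be a resolution of the Zariski closure
of $w$ in $W_\bC$. If $Y$ is a point, all heights of $w$ vanish. Otherwise,
$Y$ is a base change of the generic fiber of a smooth projective family over a
$k$-variety. The total space of this family dominates $W$, because $w$ is
generic over $k$. The normal bundle of a fiber is trivial, so taking a maximal
minor of the differential shows that $K_Y-K_W|_Y$ is effective.

Define $Y$ over a finitely generated subring of $\bC$, and apply Proposition
\ref{key} with a very ample $H_Y$. Since $w$ is generic in $Y$ over $\bC$, the
curves $w_j(B_j)$ lie in no member of $|\delta H_Y|$. Their genus is fixed.
Therefore
$$h_{K_W}(w)\le h_{K_Y}(w)\le2\eps h_{H_Y}(w)+O(1).$$
As $H|_Y$ is big and $\eps$ is arbitrary, this proves the case $D=0$.

(2) In general, fix a positive integer $l$. For $p\in w_j^{-1}(D)$, let $e(p)$
be the vector of contact orders with the branches of $D$, and $|e(p)|$ their
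sum. If $|e(p)|<2l$, put $b(p)=1$. Otherwise choose an integer $b(p)$ with
$$l\,b(p)\le|e(p)|\le2l\,b(p).$$
Choose signs such that $|\sum\pm b(p)|\le1+h_D(w)/l$. By Riemann--Roch, there
is a function $y_j\in K_j^*$ of order $\pm b(p)$ at these points, whose other
zeros and poles have total multiplicity at most $h_D(w)/l+O(1)$. Its degree is
at most $Ch_H(w)+O(1)$. After multiplying $y$ by a sufficiently transcendental
element of $\bC$, the point $(w,y)$ of $W\times\BP^1$ is generic over $k$.

Equip $W\times\BP^1$ with the boundary
$D\times\BP^1+W\times\{0,\infty\}$. By \cite{KKMS}, its cone complex has a
projective regular subdivision with two properties. The vectors $(e,\pm1)$ with
$|e|<2l$ generate rays, and the regions $l|b|\le|e|\le2l|b|$ are unions of
cones. Let $(W',D')$ be the corresponding toroidal modification. Then
$K_{W'}+D'$ is the pull-back of $K_W+D$.

At a point with contact vector $(e,b)$, the order of $D'$ is the sum of the
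coordinates of $(e,b)$ in the regular cone that contains it. For
$p\in w_j^{-1}(D)$ with $|e(p)|<2l$, this order is $1$. For the remaining
$p\in w_j^{-1}(D)$ it is at most $|e(p)|/l$, because every nonzero lattice
vector in the two regions has $|e|\ge l$. At all other points it is
$|\ord_py_j|$. Hence
$$h_{D'}(w,y)\le n_D(w)+2h_D(w)/l+O(1).$$
Applying (1) to $W'$, we obtain for every $\eps>0$
$$h_{K_W+D}(w)=h_{K_{W'}}(w,y)+h_{D'}(w,y)
\le n_D(w)+\eps h_H(w)+2h_D(w)/l+O(1).$$
Since $l$ is arbitrary, the theorem follows. \qed

\end{document}
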